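\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb{CP}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}

\begin{document}
\title{Positive Ricci curvature on noncompactifiable Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete K\"ahler metrics of positive Ricci curvature on Fano fibrations over a noncompact base. We show that Yau's compactification conjecture fails for manifolds of finite topological type and bounded curvature, in every dimension at least five. The base is $\C^2$, with an explicit complete metric satisfying $\Ric>0$ and $\int\Ric^2=\infty$. This metric also disproves the Yang--Yau conjecture for surfaces, and its case $k=2$ in every dimension.
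\end{abstract}

\maketitle

\section{Motivation and main results}

In \cite[Problem 71]{Y92}, Yau conjectured that a complete K\"ahler manifold of positive Ricci curvature is \emph{compactifiable}, that is, biholomorphic to the complement of a closed analytic subset in a compact K\"ahler manifold.

Let $(M,\omega)$ be an $n$-dimensional complete noncompact K\"ahler manifold with $\Ric(\omega)\ge0$, and let $B_R$ be the geodesic ball of radius $R$ around a fixed point. A companion of the above conjecture is the estimate
\begin{equation}\label{YY}
\limsup_{R\to\infty}R^{2k-2n}\int_{B_R}\Ric(\omega)^k\wedge\omega^{n-k}<\infty,\qquad 1\le k\le n,
\end{equation}
proposed by Yang \cite[Question 1.2]{Ya} as a K\"ahler form of Yau's generalized Cohn-Vossen inequality \cite[Problem 9]{Y92}. As in \cite{LZ}, we call \eqref{YY} the Yang--Yau conjecture. The known results fall into the following cases.
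\begin{itemize}
\item[(A)] Compactification.
\begin{itemize}
\item[(A1)] Mok \cite{Mo} proved quasi-projectivity assuming Euclidean volume growth, quadratic curvature decay and $\int_M\Ric^n<\infty$. Liu \cite{Li} removed the last assumption. To \cite{To} proved quasi-projectivity without Euclidean volume growth, for manifolds of finite topological type satisfying $\int_M\Ric^n<\infty$ and further curvature conditions.
\item[(A2)] Liu and Zhu \cite{LZ} recently found counterexamples for $n\ge3$. Their obstruction is topological: the examples have infinite-dimensional rational homology.
\item[(A3)] This leaves the question whether \emph{the conjecture holds for manifolds of finite topological type}, possibly under a curvature bound.
\end{itemize}
\item[(B)] The estimate \eqref{YY}.
\begin{itemize}
\item[(B1)] For $k=1$, it holds under Euclidean volume growth by Jiang and Liu \cite{JL}.
\item[(B2)] For $3\le k\le n$, it is false by \cite{LZ}. For $k=n$, Datar, Pingali and Seshadri proved it under positive bisectional curvature (see \cite[Section 1]{LZ}).
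\item[(B3)] The case $k=2$ is not reached by \cite{LZ}. It includes the question whether \emph{$\int_M\Ric^2$ is finite on every complete K\"ahler surface with $\Ric>0$}.
\end{itemize}
\end{itemize}

To our knowledge, both (A3) and (B3) were open. We answer them in the negative.

\begin{thm}\label{t1}
For every $n\ge5$ there is an $n$-dimensional complete K\"ahler manifold with positive Ricci curvature and bounded curvature which is diffeomorphic to $F\times\mathbb R^{2n-6}$, where $F$ is a Fano threefold, and which is not compactifiable.
\end{thm}

For $n=5$ the manifold is a smooth Fano fibration over the following surface.

\begin{thm}\label{t2}
For every $\gamma\in(0,1)$ there are a complete K\"ahler metric $\omega$ on $\C^2$, with positive Ricci curvature and bounded curvature, and a constant $C\ge1$ such that for all $R\ge1$,
$$C^{-1}R^3\le\operatorname{Vol}(B_R)\le CR^3,\qquad\int_{B_R}\Ric(\omega)^2\ge C^{-1}R^{1-\gamma}.$$
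\end{thm}

Taking products, we obtain

\begin{cor}\label{c1}
For every $n\ge2$ there is a complete K\"ahler metric on $\C^n$, with positive Ricci curvature and bounded curvature, for which \eqref{YY} fails for all $2\le k\le n$.
\end{cor}

The fibration can be written down explicitly.

\begin{exmp}\label{ex}
For $t\in\C$, let $F_t\subset\PP^2_x\times\PP^2_y$ be the hypersurface
\begin{equation}\label{family}
x_0(y_0^2+ty_1y_2)+x_1y_1^2+x_2y_2^2=0,
\end{equation}
and let $\cF\subset\PP^2\times\PP^2\times\C$ be the total space. The three quadratic forms in $y$ have no common zero. Hence $\cF$ is a $\PP^1$-bundle over $\PP^2_y\times\C$, and $t:\cF\to\C$ is a proper submersion. By adjunction $-K_{F_t}=\mathcal O(2,1)$, so the fibers are Fano threefolds (family 2.24 in \cite{MM}). An element $g\in\C^*$ acts on $\cF$ by multiplying $x_1$, $y_1$, $t$ by $g^2$, $g^{-1}$, $g$ respectively. Put
$$f(w)=\prod_{j\ge1}(1-2^{-j}w),$$
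and let $\pi:X\to\C^2$ be the pullback of $\cF$ by the map $(w,z)\mapsto f(w)$. By Ehresmann's theorem, $X$ is diffeomorphic to $F_0\times\mathbb R^4$. We will see that the special fiber $F_0$, which occurs over infinitely many disjoint lines, prevents a compactification.
\end{exmp}

\begin{rem}
Our starting point is the description by Y. Zhang and Z. Zhang \cite{ZZ} of a Fano fibration collapsing along the continuity method of La Nave and Tian \cite{LT}. They model the collapsing metric on a base metric plus a small multiple of a closed form whose restrictions to the fibers have prescribed positive Ricci curvature. Its volume form splits into a fiber factor and a base factor, and the variation of the fibers twists the equation on the base. We use this model in reverse. We first construct a base whose Ricci form dominates the twisting, and then the model metric itself has positive Ricci curvature when the fibers are small. The continuity equation does not have to be solved.
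\end{rem}

\begin{rem}
The metric in Theorem \ref{t2} is an instance of LeBrun's generalization \cite{Le} of the Gibbons--Hawking ansatz \cite{GH}. It can be viewed as a symplectic cut \cite{Ler} of a Gibbons--Hawking metric with infinite total charge, in the spirit of Anderson, Kronheimer and LeBrun \cite{AKL}. Entire functions with infinitely many zeros are used to degenerate fibers in \cite{AKL,LZ}, where the special fibers are singular and create homology. Lemma \ref{couple} is a form of Sternberg's minimal coupling \cite{St}. Shrinking fibers to obtain positive Ricci curvature is classical in Riemannian geometry, see e.g. \cite{Na}.
\end{rem}

\begin{rem}
We do not settle Yau's conjecture for surfaces, nor question (A3) in dimensions three and four. Theorem \ref{t1} excludes K\"ahler compactifications, which are the ones in the conjecture. We make no claim about non-K\"ahler ones.
\end{rem}

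In Section \ref{base} we construct the metric on $\C^2$. Section \ref{est} contains the estimates of its Ricci curvature and the proofs of Theorem \ref{t2} and Corollary \ref{c1}. Theorem \ref{t1} is proved in Section \ref{total}.

\section{Construction of base metrics}\label{base}

Fix $\gamma\in(0,1)$ and put $\eps_0=1/100$. The letters $c$ and $C$ denote positive constants which may change from line to line. We work on the half-space
$$H=\{(w,\mu)\in\C\times\mathbb R\mid\mu\ge0\},\qquad w=w_1+\ii w_2,$$
and write $\ell=(1+|w|^2+\mu^2)^{1/2}$. Subscripts on functions on $H$ denote partial derivatives, and $\nabla$ is the Euclidean gradient.

Consider the measure $d\lambda=\eps_0\gamma2^\gamma\tau^{-\gamma}d\tau$ on $[2,\infty)$. It has infinite mass, but $\int\tau^{-1}d\lambda=\eps_0$. Set $r=(|w|^2+(\mu+\tau)^2)^{1/2}$ and define
\begin{equation}\label{VW}
V=\mu+\int_2^\infty\log\frac{\mu+\tau+r}{2\tau}\,d\lambda(\tau),\qquad W=V_\mu=1+\int_2^\infty\frac{d\lambda(\tau)}{r}.
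\end{equation}
On $\{\mu>-2\}$ the first integrand is harmonic in $(w_1,w_2,\mu)$, and it is $O(\tau^{-1})$ locally uniformly. Hence $V$ and $W$ are harmonic there.

\begin{lem}\label{Wlem}
On $H$ we have
\begin{equation}\label{W1}
1\le W\le1+\eps_0,\qquad -W_\mu\ge c\,\ell^{-1-\gamma},\qquad V\ge\mu+c|w|^{1-\gamma}-C.
\end{equation}
Moreover, for every $j\ge1$,
\begin{equation}\label{W2}
|\nabla^jV|\le C_j,\qquad|\nabla^jW|\le C_j\ell^{-1-\gamma}.
\end{equation}
\end{lem}
\begin{proof}
On $H$ we have $r\ge\tau$, and $r$ is uniformly comparable to $\ell+\tau$. The first fact gives the bound for $W$. For the second inequality, restrict the integral $-W_\mu=\int(\mu+\tau)r^{-3}d\lambda$ to $2\ell\le\tau\le4\ell$. For the third, note that the integrand of $V$ is nonnegative, and is at least $\log\frac32$ if $\tau\le|w|/2$.

The derivatives of order $j\ge1$ of $\log(\mu+\tau+r)$ are homogeneous of degree $-j$ in $(w,\mu+\tau)$. They are smooth on $\{\mu+\tau\ge0\}$ away from the origin, so they are $O(r^{-j})$. Therefore
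$$|\nabla^j(V-\mu)|\le C_j\int_0^\infty\tau^{-\gamma}(\ell+\tau)^{-j}d\tau\le C_j\ell^{1-\gamma-j},$$
and \eqref{W2} follows. Lemma \ref{Wlem} is proved.
\end{proof}

We will use the abbreviations
$$Y=\mu W,\qquad Q=W+\frac1\mu=\frac{1+Y}{\mu}.$$
For fixed $w$, the function $\mu e^{V}$ has derivative $e^V(1+Y)>0$ and maps $[0,\infty)$ onto itself. So the equation
\begin{equation}\label{mu}
|z|^2=\mu e^{V(w,\mu)}
\end{equation}
defines $\mu$ as a smooth function of $(w,z)\in\C^2$, and $(w,\mu):\C^2\to H$ is proper and surjective. From now on smooth functions on $H$ are regarded as smooth functions on $\C^2$. Define a smooth positive $(1,1)$-form on $\C^2$ by
\begin{equation}\label{omega}
\omega=\frac W2\ii\,dw\wedge d\bar w+\frac{2e^{-V}}{1+Y}\ii\,(dz-zV_wdw)\wedge(d\bar z-\bar zV_{\bar w}d\bar w).
\end{equation}

On $\{z\ne0\}$, applying $\partial$ to the logarithm of \eqref{mu} gives
\begin{equation}\label{dmu}
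\frac{dz}z-V_wdw=Q\,\partial\mu=\frac Q2d\mu+\ii\,\Theta,
\end{equation}
where $\Theta=d\arg z-\frac12(V_{w_1}dw_2-V_{w_2}dw_1)$. Thus
\begin{equation}\label{omega2}
\omega=\frac W2\ii\,dw\wedge d\bar w+2Q\ii\,\partial\mu\wedge\bar\partial\mu=W\,dw_1\wedge dw_2+2\,d\mu\wedge\Theta,
\end{equation}
and the associated Riemannian metric is
\begin{equation}\label{riem}
W|dw|^2+Q\,d\mu^2+4Q^{-1}\Theta^2.
\end{equation}
Since $V$ is harmonic, we also have
\begin{equation}\label{dTheta}
2\,d\Theta=W_\mu\,dw_1\wedge dw_2+W_{w_1}dw_2\wedge d\mu+W_{w_2}d\mu\wedge dw_1.
\end{equation}

\begin{lem}\label{geom}
The form $\omega$ is a complete K\"ahler metric, and the distance $d$ from the origin satisfies
\begin{equation}\label{dist}
(|w|^2+\mu^2)^{1/2}\le d\le2(|w|+\mu+\sqrt\mu).
\end{equation}
Every $p\in\C^2$ is the center of a holomorphic chart of fixed size in which $\omega$ is uniformly equivalent to the Euclidean metric, and in which $\omega$, $\mu-\mu(p)$ and $V-V(p)$ are bounded in every $C^j$ norm, independently of $p$. In particular, $\omega$ has bounded curvature.
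\end{lem}
\begin{proof}
By \eqref{omega2} and \eqref{dTheta}, $d\omega=0$ on $\{z\ne0\}$, hence everywhere. By \eqref{riem}, the proper map $(w,\mu)$ is $1$-Lipschitz. This gives completeness and the lower bound for $d$. For the upper bound, go from the origin to $(w,0)$ along a segment in $\{z=0\}$, and then along a ray in the $z$-plane.

If $\mu(p)\le1$, we use the coordinates $(w,z')$, where $z'=e^{-V(p)/2}z$. Then \eqref{mu} reads $|z'|^2=\mu e^{V-V(p)}$. On the unit polydisc around $p$, the functions $\mu$ and $V-V(p)$ are bounded by Lemma \ref{Wlem}, and the $\mu$-derivative of the right hand side is bounded below. The assertions follow from \eqref{W2}, implicit differentiation and \eqref{omega}.

If $\mu(p)>1$, we use the coordinates $(w,\log z)$ and the equation $2\Rea\log z=\log\mu+V$. Its right hand side has $\mu$-derivative $Q\in[1,4]$ as long as $\mu\ge\frac12$. So the same argument applies on a polydisc of small fixed radius. Lemma \ref{geom} is proved.
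\end{proof}

\begin{lem}\label{hess}
For a real smooth function $u$ on $\{\mu>0\}$ we have
\begin{align}\label{hess1}
\ddb u={}&\Big(u_{w\bar w}+\frac{u_\mu W_\mu}{4Q}\Big)\ii\,dw\wedge d\bar w+2\Rea\Big[\Big(u_{w\mu}-\frac{u_\mu W_w}Q\Big)\ii\,dw\wedge\bar\partial\mu\Big]\nonumber\\
&+\Big(u_{\mu\mu}-\frac{u_\mu Q_\mu}Q\Big)\ii\,\partial\mu\wedge\bar\partial\mu.
\end{align}
\end{lem}
\begin{proof}
The chain rule gives $\ddb u=\mathcal H(u)+u_\mu\ddb\mu$, where
$$\mathcal H(u)=u_{w\bar w}\ii\,dw\wedge d\bar w+2\Rea\big[u_{w\mu}\ii\,dw\wedge\bar\partial\mu\big]+u_{\mu\mu}\ii\,\partial\mu\wedge\bar\partial\mu.$$
The function $v=\log\mu+V=\log|z|^2$ is pluriharmonic and $v_\mu=Q$. Hence $\ddb\mu=-Q^{-1}\mathcal H(v)$. It remains to insert $v_{w\bar w}=-\frac14W_\mu$, $v_{w\mu}=W_w$ and $v_{\mu\mu}=Q_\mu$.
\end{proof}

\section{Estimates and positivity on the base}\label{est}

We write $\rho=\Ric(\omega)$. For $\mu>0$ introduce
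$$\sigma=\frac Y{1+Y},\quad A=-\frac{\mu W_\mu}W,\quad P=-\frac{2\mu W_w}W,\quad B=\frac{\mu^2W_{\mu\mu}}W,\quad\Gamma=\frac{2\mu^2W_{w\mu}}W.$$
Given a $(1,0)$-vector $\xi$ at a point with $z\ne0$, put
$$\zeta=\tfrac12dw(\xi),\qquad\kappa=\partial\mu(\xi),\qquad\beta=(1-A)\kappa-P\zeta.$$
We identify real $(1,1)$-forms with Hermitian forms, so that $\ii\,\partial\mu\wedge\bar\partial\mu$ takes the value $|\kappa|^2$ on $\xi$.

\begin{lem}\label{riclem}
The quantity $I=\mu^2(1+Y)\rho(\xi,\bar\xi)$ is given by
\begin{align}\label{ric}
I={}&2\sigma|\beta|^2+\big(B+(1-\sigma)|P|^2+\sigma A(1-A)\big)|\zeta|^2\nonumber\\
&+2\Rea\big[(AP-\Gamma)\zeta\bar\kappa\big]+(A+A^2-B)|\kappa|^2.
\end{align}
\end{lem}
\begin{proof}
By \eqref{omega}, $\omega^2$ is a constant multiple of $WQ^{-1}|z|^{-2}$ times the Euclidean volume form. So on $\{z\ne0\}$ we have $\rho=\ddb\log(1+Y^{-1})$. With $u=\log Y$, this says
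$$(1+Y)\rho=\sigma\ii\,\partial u\wedge\bar\partial u-\ddb u.$$
Using that $W$ is harmonic, we compute
\begin{gather*}
\mu u_\mu=1-A,\qquad2\mu u_w=-P,\qquad\mu Q_\mu/Q=-(1-\sigma+\sigma A),\\
4\mu^2u_{w\bar w}=-B-|P|^2,\qquad2\mu^2u_{w\mu}=\Gamma-AP,\qquad\mu^2u_{\mu\mu}=B-A^2-1.
\end{gather*}
Thus $\mu\,\partial u(\xi)=\beta$, and Lemma \ref{hess} gives
\begin{align*}
-\mu^2\ddb u(\xi,\bar\xi)={}&\big(B+|P|^2+\sigma A(1-A)\big)|\zeta|^2+2\Rea\big[(AP-\Gamma-\sigma(1-A)P)\zeta\bar\kappa\big]\\
&+\big(A+A^2-B+\sigma(1-A)^2\big)|\kappa|^2.
\end{align*}
Finally, $\sigma(1-A)^2|\kappa|^2-2\sigma(1-A)\Rea[P\zeta\bar\kappa]=\sigma|\beta|^2-\sigma|P|^2|\zeta|^2$. Lemma \ref{riclem} is proved.
\end{proof}

We will compare $\rho$ with the form
$$\underline\omega=\mu^{-1}\ii\,\partial\mu\wedge\bar\partial\mu+\ell^{-1-\gamma}\ii\,dw\wedge d\bar w.$$
Its first summand is $\frac1{2(1+Y)}$ times the second summand in \eqref{omega}. Hence $\underline\omega$ is smooth and positive on $\C^2$, and
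\begin{equation}\label{under}
c\,\ell^{-2}\omega\le\underline\omega\le C\omega\ \text{ on }\C^2,\qquad c\,\ell^{-1-\gamma}\omega\le\underline\omega\ \text{ on }\{\mu\le1\}.
\end{equation}
The following is the main estimate of this section.

\begin{thm}\label{pos}
On $\C^2$ we have $\rho\ge c(1+\mu)^{-3}\underline\omega$. In particular, $\rho\ge c\,\ell^{-5}\omega$.
\end{thm}
\begin{proof}
By continuity it suffices to work at a point with $\mu>0$. For a function $h$ of $\tau$ write
$$\langle h\rangle=\frac1W\int_2^\infty\frac{h}{r}\,d\lambda,$$
so that $\langle1\rangle\le\eps_0$. Put
$$a=\frac{\mu(\mu+\tau)}{r^2},\qquad b=\frac{\mu\bar w}{r^2},\qquad s=\frac\mu{\mu+2},\qquad T=\langle a^2\rangle.$$
Differentiating \eqref{VW} gives
$$A=\langle a\rangle,\qquad P=\langle b\rangle,\qquad B=\langle2a^2-|b|^2\rangle,\qquad\Gamma=3\langle ab\rangle.$$
Since $\tau\ge2$, we have $a^2+|b|^2=\mu^2r^{-2}\le sa$. In particular $a\le s$ and $\langle|b|^2\rangle\le sA-T$. Together with the Cauchy--Schwarz inequality, this yields
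\begin{gather}
A\le\eps_0s,\qquad A^2\le\eps_0T,\qquad|P|^2\le\eps_0sA,\label{cs1}\\
3T-sA\le B\le2sA,\qquad|AP-\Gamma|\le4\sqrt{sAT}.\label{cs2}
\end{gather}
Moreover, $W\ge1$ implies $\sigma\ge\mu/(1+\mu)$, so
\begin{equation}\label{sig}
\sigma-s\ge\frac s{1+\mu}.
\end{equation}

We now estimate the terms of \eqref{ric}. The coefficient of $|\zeta|^2$ is at least $(3-\eps_0)T+(\sigma-s)A$. The coefficient of $|\kappa|^2$ is at least $-2sA$. The mixed term is at least
$$-8\sqrt{sAT}\,|\zeta||\kappa|\ge-T|\zeta|^2-16sA|\kappa|^2.$$
Therefore
\begin{equation}\label{I1}
I\ge2\sigma|\beta|^2+\big((2-\eps_0)T+(\sigma-s)A\big)|\zeta|^2-18sA|\kappa|^2.
\end{equation}
Since $(1-A)\kappa=\beta+P\zeta$ and $A\le\eps_0$, \eqref{cs1} gives
\begin{equation}\label{kap}
|\kappa|^2\le3|\beta|^2+3\eps_0sA|\zeta|^2.
\end{equation}
By \eqref{cs1} and \eqref{sig}, $sA\le\eps_0\sigma$ and $s^2A^2\le\eps_0T$. Hence
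$$18sA|\kappa|^2\le54\eps_0\sigma|\beta|^2+54\eps_0^2T|\zeta|^2\le\sigma|\beta|^2+T|\zeta|^2.$$
Inserting this into \eqref{I1}, and then using \eqref{sig} and \eqref{kap}, we obtain
$$I\ge\sigma|\beta|^2+(\sigma-s)A|\zeta|^2\ge\frac s{1+\mu}\big(|\beta|^2+A|\zeta|^2\big)\ge\frac s{4(1+\mu)}\big(|\kappa|^2+A|\zeta|^2\big).$$
In other words,
$$\rho(\xi,\bar\xi)\ge\frac1{4(1+\mu)(2+\mu)(1+Y)}\Big(\frac{|\kappa|^2}\mu-\frac{W_\mu}W|\zeta|^2\Big).$$
The conclusion follows from \eqref{W1} and \eqref{under}. Theorem \ref{pos} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Lemma \ref{geom} and Theorem \ref{pos}, $\omega$ is complete, with bounded curvature and $\rho>0$. By \eqref{omega2},
\begin{equation}\label{vol}
\omega^2=4W\,dw_1\wedge dw_2\wedge d\mu\wedge\Theta.
\end{equation}
Here $\Theta$ has integral $2\pi$ on each circle on which $(w,\mu)$ is constant. So the volume estimate follows from \eqref{dist}.

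On $\{\mu\le1\}$ we have $\rho^2\ge c\,\underline\omega^2\ge c\,\ell^{-1-\gamma}\omega^2$. By \eqref{dist}, $\{|w|<R,\ \mu\le1\}\subset B_{2R+4}$. Thus, for $R\ge1$,
$$\int_{B_{2R+4}}\rho^2\ge c\int_{|w|<R}(1+|w|)^{-1-\gamma}dw_1dw_2\ge cR^{1-\gamma}.$$
Since $\rho>0$, the remaining bounded range of radii is covered by adjusting the constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
The metric
\begin{equation}\label{line}
\omega'=(1+|u|^2)^{-1/2}\ii\,du\wedge d\bar u
\end{equation}
on $\C$ is complete, with bounded positive curvature and quadratic area growth. Let $\hat\omega$ be the product of $\omega$ with $n-2$ copies of $\omega'$, and let $2\le k\le n$. All terms in the expansion of $\Ric(\hat\omega)^k\wedge\hat\omega^{n-k}$ are nonnegative. One of them is the product of $\rho^2$, the Ricci forms of $k-2$ of the factors $\C$, and the area forms of the other $n-k$. The ball $B_R$ contains the product of the balls of radius $R/\sqrt n$. So the integral in \eqref{YY} is at least $cR^{1-\gamma}R^{2n-2k}$ for large $R$.
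\end{proof}

Next we prepare the twisting which will be used in Section \ref{total}. Call a real smooth function $u$ on $\C^2$ \emph{admissible} if it is bounded and, for some $C$,
$$\ii\,\partial u\wedge\bar\partial u\le C\rho,\qquad-C\rho\le\ddb u\le C\rho.$$
A smooth function on $H$ is \emph{rapidly decreasing} if each of its derivatives, including the function itself, is $O(\ell^{-N})$ for every $N$.

\begin{lem}\label{adm}
A real smooth function $u$ on $H$ is admissible in each of the following cases:
\begin{itemize}
\item[(1)] $u$ is rapidly decreasing;
\item[(2)] $u$ vanishes for $\mu\ge1$, the functions $u,u_\mu,u_{\mu\mu}$ are bounded, and $u_w,u_{w\bar w},u_{w\mu}$ are $O(\ell^{-1-\gamma})$.
\end{itemize}
\end{lem}
\begin{proof}
We have $\partial u=u_wdw+u_\mu\partial\mu$, $Q\ge1$ and $\mu|Q_\mu/Q|\le1$. Also $|dw|_\omega\le C$ and $|\partial\mu|_\omega^2\le C\min(\mu,1)$. In case (1), Lemma \ref{hess} shows that $|\partial u|_\omega$ and $|\ddb u|_\omega$ are $O(\ell^{-5})$. In case (2), the three coefficients in \eqref{hess1} are $O(\ell^{-1-\gamma})$, $O(\ell^{-1-\gamma})$ and $O(\mu^{-1})$. So $\pm\ddb u$ and $\ii\,\partial u\wedge\bar\partial u$ are at most $C\underline\omega$ on $\{\mu\le1\}$. In both cases we conclude by Theorem \ref{pos}.
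\end{proof}

Fix $\Phi\in C^\infty([0,\infty))$ with $\Phi(\mu)=\log\mu$ for $\mu\ge1$, and set
$$\varphi=V+\Phi(\mu),\qquad\chi=\ddb\varphi.$$
Then $\varphi$ is smooth on $\C^2$ and equals $\log|z|^2$ where $\mu\ge1$. So $\chi$ is supported in $\{\mu\le1\}$.

\begin{lem}\label{chi}
We have $|\chi|_\omega\le C$ and $-C\rho\le\chi\le C\rho$. The functions $u_1=2\chi\wedge\omega/\omega^2$ and $u_2=\chi^2/\omega^2$ are admissible.
\end{lem}
\begin{proof}
Put $\nu=(1-\mu\Phi')/(1+Y)$. This is a smooth function on $H$ which vanishes for $\mu\ge1$. Recall that $\ddb u=d\operatorname{Im}\partial u$ for real $u$. On $\{z\ne0\}$, \eqref{dmu} therefore gives
$$\chi=\ddb(\Phi-\log\mu)=-d(\nu\Theta)=-\nu_\mu\,d\mu\wedge\Theta-\sum_{j=1}^2\nu_{w_j}dw_j\wedge\Theta-\nu\,d\Theta.$$
On $\{\mu\le1\}$, the first term on the right is a bounded multiple of $\mu^{-1}\ii\,\partial\mu\wedge\bar\partial\mu$. There we also have $\nu_{w_j}=O(\mu\ell^{-1-\gamma})$ and $|\Theta|_\omega\le C\mu^{-1/2}$. So, by \eqref{dTheta} and \eqref{W2}, the remaining terms have norm $O(\ell^{-1-\gamma})$. Hence $\pm\chi\le C\underline\omega$, and the first two assertions follow from \eqref{under} and Theorem \ref{pos}.

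From \eqref{omega2}, \eqref{dTheta} and \eqref{vol} we get
$$u_1=-\frac{(\nu W)_\mu}{2W},\qquad u_2=\frac{\nu\,\nabla\nu\cdot\nabla W}{4W}.$$
These are smooth functions of $\mu$, $W$ and $\nabla W$ which vanish for $\mu\ge1$. By \eqref{W2} they satisfy condition (2) of Lemma \ref{adm}. Lemma \ref{chi} is proved.
\end{proof}

Let $f$ be as in Example \ref{ex}. For $\eps,\eps'\in(0,1)$ define a positive function and a $(1,0)$-form on $\C^2$ by
\begin{equation}\label{alpha}
\alpha=\eps'e^{-\eps\varphi/2},\qquad\psi=\alpha\,(df-\eps f\,\partial\varphi).
\end{equation}

\begin{lem}\label{psi}
There is a constant $C_\eps$, independent of $\eps'$, such that
$$\alpha|f|+|\psi|_\omega\le C_\eps\eps',\qquad\ii\,\psi\wedge\bar\psi\le C_\eps\eps'\rho.$$
The functions $u_3=2\ii\,\psi\wedge\bar\psi\wedge\omega/\omega^2$ and $u_4=2\ii\,\psi\wedge\bar\psi\wedge\chi/\omega^2$ are admissible.
\end{lem}
\begin{proof}
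We have $\log|f|\le\sum_j\log(1+2^{-j}|w|)\le C\log^2(2+|w|)$. By Cauchy's estimates, a bound of the same form holds for each derivative of $f$. By Lemma \ref{Wlem}, $\varphi\ge\mu+c|w|^{1-\gamma}-C$, and the derivatives of $\varphi$ of positive order are bounded on $H$. Hence $e^{-\eps\varphi/2}f$ and $e^{-\eps\varphi/2}f'$ are rapidly decreasing, and
$$\psi=\eps'(\psi_1dw+\psi_2\,\partial\mu),$$
where $\psi_1,\psi_2$ are rapidly decreasing and independent of $\eps'$. The inequalities follow, since $\rho\ge c\,\ell^{-5}\omega$.

Now expand the forms in the coframe $dw_1,dw_2,d\mu,\Theta$. The coefficients of $\omega$, $\chi$ and $\partial\mu=\frac12d\mu+\ii\frac\mu{1+Y}\Theta$ are smooth on $H$, and their derivatives grow at most polynomially. By \eqref{vol}, $u_3$ and $u_4$ are thus rapidly decreasing, and Lemma \ref{adm} applies. Lemma \ref{psi} is proved.
\end{proof}

\section{Ricci curvature and compactifications of the total space}\label{total}

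Let $\cF$ and $\pi:X\to\C^2$ be as in Example \ref{ex}, and let $\mathrm{pr}:X\to\cF$ be the natural map. We omit $\pi^*$ for forms and functions pulled back from $\C^2$. The $\C^*$-action lifts to the line bundle $K_{\cF/\C}^{-1}$, the determinant of the vertical tangent bundle, and $\mathrm{pr}^*K^{-1}_{\cF/\C}=K^{-1}_{X/\C^2}$. Below, ``invariant'' means invariant under $S^1\subset\C^*$.

As in \cite[Section 2]{ZZ}, we begin by prescribing the Ricci form of a fiber. Choose an invariant K\"ahler form $\omega_F\in2\pi c_1(F_0)$. By Yau's theorem \cite{Y78} there is a unique K\"ahler form $\overline\omega_F\in2\pi c_1(F_0)$ with $\Ric(\overline\omega_F)=\omega_F$. It is invariant by uniqueness, so it is the curvature of an invariant Hermitian metric on $K_{F_0}^{-1}$. Extending and averaging, we get an invariant metric $h_1$ on $K^{-1}_{\cF/\C}$ whose curvature $\theta_1$ restricts to $\overline\omega_F$ on $F_0$.

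For small $|t|$, the form $\theta_1|_{F_t}$ is K\"ahler. The volume forms of these K\"ahler forms define a second invariant metric $h_2$ on $K^{-1}_{\cF/\C}$, whose curvature $\theta_2$ restricts to $\omega_F$ on $F_0$. Fix $t_0>0$ such that $\theta_1$ and $\theta_2$ are defined and fiberwise positive on a neighborhood of the compact set $\mathcal K=\{|t|\le t_0\}\subset\cF$. Fix also a K\"ahler form $\theta$ on $\cF$. On $\mathcal K$ we then have
\begin{equation}\label{theta}
\theta_1=\theta_1^v+m_0\ii\,dt\wedge d\bar t,\qquad\theta_2\ge c_0\theta-C\ii\,dt\wedge d\bar t.
\end{equation}
Here $c_0>0$, $m_0$ is a smooth invariant function, and $\theta^v_1$ is the semipositive form of rank three which agrees with $\theta_1$ on the vertical tangent space and has its $\theta_1$-orthogonal complement as kernel.

Given $\eps$, we always take $\eps'$ so small that $\alpha|f|\le t_0/2$. This is possible by Lemma \ref{psi}. Using the $\C^*$-action, define a smooth map
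$$\Psi=\alpha\cdot\mathrm{pr}:X\to\mathcal K,$$
which is biholomorphic from each fiber of $\pi$ onto a fiber of $\cF$. For a function $u$ on $\mathcal K$ write $\tilde u=u\circ\Psi$. For an invariant metric $h$ on a $\C^*$-equivariant line bundle $\mathcal L\to\cF$, given near $\mathcal K$, define a metric $\tilde h$ on $\mathrm{pr}^*\mathcal L$ by $|e|_{\tilde h}=|\alpha\cdot e|_h$.

For $p\in\C^2$, let $G_p$ be the complex affine function with $G_p(p)=0$ and $dG_p=\partial\varphi(p)$. Then
$$\Psi_p=\big(\alpha(p)e^{-\eps G_p}\big)\cdot\mathrm{pr}$$
is a holomorphic map. At the points of $\pi^{-1}(p)$ we have $\Psi_p=\Psi$ and $\Psi_p^*dt=\psi$.

\begin{lem}\label{couple}
Let $\theta_h$ be the curvature of $h$. There is a smooth invariant function $m_h$ on $\mathcal K$, depending only on $h$, such that the curvature of $\tilde h$ at the points of $\pi^{-1}(p)$ is
$$\Psi_p^*\theta_h+\eps\,\tilde m_h\,\chi.$$
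Similarly, for a real smooth invariant function $u$ near $\mathcal K$, there is a smooth invariant function $m_u$ such that, at the same points,
$$d\tilde u=\Psi_p^*du,\qquad\ddb\tilde u=\Psi_p^*\ddb u+\eps\,\tilde m_u\,\chi.$$
\end{lem}
\begin{proof}
The function $\varphi_p=\varphi-\varphi(p)-2\Rea G_p$ vanishes to second order at $p$, and
$$\alpha=\alpha(p)\,|e^{-\eps G_p}|\,e^{-\eps\varphi_p/2}.$$
For small real $s$ and $0\ne e\in\mathcal L_x$, put $N(s,x)=-\log\big(|e^{-s/2}\cdot e|_h^2/|e|_h^2\big)$. The action of $\alpha(p)e^{-\eps G_p}$ identifies $\mathrm{pr}^*\mathcal L$ holomorphically with $\Psi_p^*\mathcal L$. Since $h$ is invariant, near $\pi^{-1}(p)$ this identification gives
$$\tilde h=e^{-N(\eps\varphi_p,\Psi_p)}\,\Psi_p^*h.$$
We can write $N(s,x)=sN_1(s,x)$ with $N_1$ smooth. Since $\varphi_p$ and $d\varphi_p$ vanish at $p$, on $\pi^{-1}(p)$ we get
$$dN(\eps\varphi_p,\Psi_p)=0,\qquad\ddb N(\eps\varphi_p,\Psi_p)=\eps N_1(0,\Psi_p)\,\chi.$$
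So we take $m_h=N_1(0,\cdot)$. For the second assertion, apply this to the metric $e^{-u}$ on the trivial bundle. Lemma \ref{couple} is proved.
\end{proof}

Let $\tilde\theta_1,\tilde\theta_2$ be the curvature forms of $\tilde h_1,\tilde h_2$, and let $m_j=m_{h_j}$ for $j=1,2$. For $\delta>0$ consider the closed $(1,1)$-form
$$\omega_\delta=\omega+\delta\,\tilde\theta_1$$
on $X$.

\begin{thm}\label{metric}
If $\eps$, $\eps'$ and $\delta$ are chosen sufficiently small, in this order, then $\omega_\delta$ is a complete K\"ahler metric on $X$ with positive Ricci curvature and bounded curvature.
\end{thm}
\begin{proof}
We divide the proof into four steps.

\smallskip
\noindent\underline{Step 1: choice of $\eps$ and $\eps'$.} Define a semipositive form $\Lambda$ on $X$ by $\Lambda=\Psi_p^*\theta$ at the points of $\pi^{-1}(p)$. It is positive on vertical vectors, so $\Lambda+\rho>0$ on $X$. By \eqref{theta} and Lemmas \ref{couple} and \ref{chi},
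$$\tilde\theta_2\ge c_0\Lambda-C_0\ii\,\psi\wedge\bar\psi-C_0\eps\rho,$$
where $C_0$ is independent of $\eps$ and $\eps'$. Fix $\eps$ with $C_0\eps\le\frac14$. Then, by Lemma \ref{psi}, fix $\eps'$ such that $C_0\ii\,\psi\wedge\bar\psi\le\frac14\rho$. This gives
\begin{equation}\label{rel}
\rho+\tilde\theta_2\ge\tfrac12\rho+c_0\Lambda.
\end{equation}

\noindent\underline{Step 2: the volume form.} By \eqref{theta} and Lemma \ref{couple}, at the points of $\pi^{-1}(p)$ we have
\begin{equation}\label{split}
\omega_\delta=\delta\,\Psi_p^*\theta_1^v+(\omega+\delta\,\Xi),\qquad\Xi=\tilde m_0\ii\,\psi\wedge\bar\psi+\eps\,\tilde m_1\chi.
\end{equation}
At each point, $\Xi$ is the pullback of a $(1,1)$-form on $T_p\C^2$, and $|\Xi|_\omega\le C$ by Lemmas \ref{chi} and \ref{psi}. So for small $\delta$ we have $\omega+\delta\,\Xi\ge\frac12\omega$. Hence $\omega_\delta$ is K\"ahler and $\omega_\delta\ge\frac12\pi^*\omega$. Since $\pi$ is proper and $\omega$ is complete, $\omega_\delta$ is complete. Moreover, \eqref{split} gives
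$$\omega_\delta^5=10\,\delta^3J\,\tilde\theta_1^3\wedge\omega^2,$$
where
\begin{equation}\label{J}
J=\frac{(\omega+\delta\,\Xi)^2}{\omega^2}=1+\delta\big(\tilde m_0u_3+\eps\,\tilde m_1u_1\big)+\delta^2\big(\eps\,\tilde m_0\tilde m_1u_4+\eps^2\tilde m_1^2u_2\big).
\end{equation}
On each fiber of $\pi$ we have $\tilde\theta_1=\Psi^*\theta_1$. So the fiberwise volume forms of $\tilde\theta_1$ define the metric $\tilde h_2$ on $K^{-1}_{X/\C^2}$. Therefore
\begin{equation}\label{ricX}
\Ric(\omega_\delta)=\rho+\tilde\theta_2-\ddb\log J.
\end{equation}

\noindent\underline{Step 3: positivity.} Consider the bounded real smooth functions $u$ on $X$ for which $\ii\,\partial u\wedge\bar\partial u$ and $\pm\ddb u$ are at most $C(\Lambda+\rho)$, for some $C$ depending on $u$. By the Leibniz rule and the Cauchy--Schwarz inequality, they form an algebra. It contains $u_1,\dots,u_4$ by Lemmas \ref{chi} and \ref{psi}. It contains $\tilde m_0$ and $\tilde m_1$ by Lemmas \ref{couple} and \ref{chi} and the compactness of $\mathcal K$. So it contains the coefficients of $\delta$ and $\delta^2$ in \eqref{J}, which do not depend on $\delta$. Hence, for small $\delta$,
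$$\ddb\log J\le J^{-1}\ddb J\le C\delta(\Lambda+\rho),$$
with $C$ independent of $\delta$. By \eqref{rel} and \eqref{ricX}, $\Ric(\omega_\delta)>0$ once $\delta$ is small. We fix such a $\delta$.

\smallskip
\noindent\underline{Step 4: bounded curvature.} Let $U$ be the chart around $p\in\C^2$ given by Lemma \ref{geom}. The function $\varphi-\varphi(p)$ is bounded on $U$ in every $C^j$ norm, uniformly in $p$. After shrinking the charts by a fixed factor, we may assume $\frac12\le\alpha/\alpha(p)\le2$ on $U$. The action of the constant $\alpha(p)$ identifies $\pi^{-1}(U)$ with the pullback of $\mathcal K$ by the holomorphic function $\alpha(p)f$, which is bounded by $t_0$ on $U$.

Cover $\mathcal K$ by finitely many holomorphic charts in which $t$ is a coordinate. Together with $U$ they give charts of fixed size on $\pi^{-1}(U)$. In these charts, a potential of $\tilde\theta_1$ is a fixed smooth function of $\alpha/\alpha(p)$, $\alpha(p)f$ and the fiber coordinates. So $\omega_\delta$ is uniformly bounded in every $C^j$ norm on slightly smaller charts. By \eqref{split} it is also uniformly positive there. Hence its curvature is bounded.

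Theorem \ref{metric} is proved.
\end{proof}

It remains to rule out a compactification. We use the following facts about the Barlet space of compact $1$-cycles of a compact complex manifold \cite{Ba}. It is a reduced complex space on which addition is holomorphic. The cycles meeting a given closed analytic subset form a closed analytic subset. Integrals of closed forms over cycles are locally constant. If the manifold is K\"ahler, then the cycles of area at most a given number form a compact subspace \cite{Lie,Fu}.

\begin{thm}\label{noncomp}
For every $m\ge0$, the manifold $X'=X\times\C^m$ is not compactifiable.
\end{thm}
\begin{proof}
Forgetting $y$ defines a conic bundle $q:X'\to\PP^2_x\times\C^{m+2}$, whose fibers are the plane conics \eqref{family} with $t=f(w)$. Regarded as cycles, the fibers depend continuously on the base point, and the smooth ones are dense among them. The quadratic form \eqref{family} has rank one exactly when $x=[0:1:0]$, or $x=[0:0:1]$, or $x=[1:0:0]$ and $t=0$. So the set of points over which the fiber is a double line is
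$$S=\big(\{[0:1:0],[0:0:1]\}\times\C^{m+2}\big)\cup\big(\{[1:0:0]\}\times f^{-1}(0)\times\C^{m+1}\big).$$
It has infinitely many connected components.

The \emph{bidegree} of a compact $1$-cycle in $X'$ is the pair of its degrees on $\mathcal O(1,0)$ and $\mathcal O(0,1)$. An irreducible compact curve of bidegree $(0,2)$ projects to a point in $\C^{m+2}$ and to a point in $\PP^2_x$. So it lies in a fiber of $q$, and for degree reasons it is a smooth fiber.

Suppose that $X'=\overline X\setminus E$, where $\overline X$ is a compact K\"ahler manifold and $E$ is a closed analytic subset. Let $a$ be the common area of the fibers of $q$ in $\overline X$. Let $\mathcal C$ be the compact complex space of nonzero $1$-cycles of $\overline X$ with area at most $a$. By Remmert's proper mapping theorem, the cycles of the form $Z+Z'$ with $Z,Z'\ne0$ form a closed analytic subset $\mathcal R\subset\mathcal C$. Likewise, the cycles of the form $2Z$ form a closed analytic subset $\mathcal N$. The closure $\mathcal I$ of $\mathcal C\setminus\mathcal R$ is a union of irreducible components of $\mathcal C$.

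The cycles in $\mathcal I\cap\mathcal N$ which do not meet $E$ form a Zariski open subset of a compact complex space. So this set has finitely many connected components. The bidegree is locally constant on it. Hence its subset $\Sigma$ of cycles of bidegree $(0,2)$ also has finitely many connected components.

Every double-line fiber of $q$ is a limit of smooth fibers, and so belongs to $\Sigma$. Conversely, a cycle $Z\in\Sigma$ is a limit of reduced irreducible cycles $Z_j$. For large $j$ they lie in $X'$ and have bidegree $(0,2)$, so they are fibers of $q$. Their base points converge, since $Z$ is compact in $X'$. Thus $Z$ is a fiber of $q$, and it is a double line because $Z\in\mathcal N$.

It follows that $q$ induces a continuous surjection $\Sigma\to S$. This is impossible, because $S$ has infinitely many connected components. Theorem \ref{noncomp} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
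Equip $X\times\C^{n-5}$ with the product of the metric in Theorem \ref{metric} and $n-5$ copies of \eqref{line}. It is complete, with positive Ricci curvature and bounded curvature. By Example \ref{ex} it is diffeomorphic to $F_0\times\mathbb R^{2n-6}$, and by Theorem \ref{noncomp} it is not compactifiable.
\end{proof}

\end{document}
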